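# Minimal entropy and the volume of representations for SL(N,ℝ)/SO(N) in large rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a representation of a closed hyperbolic surface group in $PSL(2,\mathbb R)$, the Milnor–Wood inequality bounds the area of the representation by the area of the surface. Besson, Courtois and Gallot [BCG4] gave a version in higher dimension, in which the bound involves the entropy of an arbitrary metric.

Let $(X,g_0)$ be a symmetric space of noncompact type, of dimension $n$, with volume form $\omega$. Let $(Y,g)$ be a closed connected oriented Riemannian $n$-manifold, and let $\rho:\pi_1(Y)\to \mathrm{Isom}^+(X)$ be a representation.

**Definition 1.1.** The volume of $\rho$ is $\operatorname{vol}(\rho)=\int_Y f^*\omega$, where $f:\widetilde Y\to X$ is any smooth equivariant map. The entropy $\operatorname{Ent}(Y,g)$ is the exponential growth rate of the volume of balls in $\widetilde Y$.

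We prove the following.

**Theorem 1.2.** *There is an integer $N_0$ such that, for $N\ge N_0$ and $X=SL(N,\mathbb R)/SO(N)$:*

*i)* $\displaystyle |\operatorname{vol}(\rho)|\le \Big(\frac{\operatorname{Ent}(Y,g)}{\operatorname{Ent}(X,g_0)}\Big)^n\operatorname{vol}(Y,g)$;

*ii) equality holds if and only if there is a $\rho$-equivariant homothety of $\widetilde Y$ onto $X$.*

In particular, on every compact quotient of these spaces, the locally symmetric metrics are the only minimizers of entropy at fixed volume. This is the entropy rigidity conjecture of Gromov, Katok and Besson–Courtois–Gallot for these spaces ([BCG3, Open Question 5], [CF3, Conjecture 1]).

The conjecture is known in rank one ([BCG2], completed in [Ru] for the Cayley plane) and for products of rank one spaces of dimension at least 3 ([CF1], [BCG4]). Merlin [Me] treats the inequality for products of hyperbolic planes. For irreducible spaces of higher rank, the inequality is known within a conformal class [BCG1] and with a non-sharp constant [CF2]. We know of no published proof for any such space; see [J] for a recent account. Our $N_0$ is not explicit, and we do not treat small $N$ or the other series.

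In rank one, the Hessian of a Busemann function is a linear function of the square of its gradient. This fails in higher rank, and the Jacobian estimate for the barycenter acquires an error term. We remove it in three ways.

1. When the error is moderate, we displace the barycenter by a vector field modelled on Matsushima's formula [Mat]. A second order correction of a projection was used by Burago and Ivanov [BI] for filling problems.
2. When it is large, we split the measure into pieces. We take the barycenter of each piece on each Grassmannian (compare [AMR]), and then the center of mass [Ka] of these points. The splitting is the Gaussian observation form of Eldan's stochastic localization [EM], iterated as in the strong regularity lemma [AFKS].
3. These two steps leave a factor $e^{O(N)}$. We eliminate it by multiplying the measures by a suitable bounded density.

Small eigenvalues of the Hessian are handled by a variant of the eigenvalue matching of [CF2]. The equality case follows the scheme of [BCG2] and [BCG4].

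## 2. Geometry of the space SL(N,ℝ)/SO(N)

### 2.1. Notation

Let $\mathfrak p$ be the space of traceless symmetric $N\times N$ matrices, so that $n=(N-1)(N+2)/2$. Let $(e_i)$ be an orthonormal basis of $\mathfrak p$. The letter $a$ runs over an orthonormal basis of $\mathfrak{so}(N)$.

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, $\|\cdot\|$ for the operator norm, and $|\cdot|_1$ for the trace norm. For a random vector, $|y|_2^2=E|y|^2$. We constantly use
$$|E[y\otimes y']|^2\le \|E[y\otimes y]\|\,|y'|_2^2,\qquad |E[y\otimes y']|_1\le |y|_2|y'|_2. \tag{1}$$
If an $n\times n$ matrix $B$ has singular values $\sigma_i$, then for any set $I$ of indices
$$\log|\det B|\le |B|_1-n+\sum_{i\in I}(1+\log\sigma_i). \tag{2}$$

The constants $c,C>0$ are absolute unless a dependence is indicated. The symbols $O$ and $o$ refer to $N\to\infty$ with all parameters fixed. The integer $N$ is always chosen last.

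### 2.2. Geodesics

Put $\ell^2=\frac{2N(N+1)}{3(N+2)}$. A *frame* at $x$ is a matrix $g$ with $x=g\,SO(N)$. It identifies $T_xX$ with $\mathfrak p$ by $\exp_xu=ge^{u/\ell}SO(N)$, and we normalize $g_0$ so that this identification is isometric.

We write $x'=xe^z$ when $ge^z$ is a frame at $x'$. This frame is the parallel transport of $g$. Put
$$\mathsf J_z=\frac{\operatorname{ad}z}{\sinh \operatorname{ad}z},\qquad \mathsf H_z=\operatorname{ad}z\,\coth\operatorname{ad}z,\qquad \Lambda(z)=\log\det\mathsf H_z .$$
The Jacobi equation gives, with covariant derivatives,
$$\ell\dot z=\mathsf J_z\dot x'-\mathsf H_z\dot x. \tag{3}$$
If $z$ has eigenvalues $z_k$, put $d_*(z)^2=\min_{t}\sum_k\min(1,(z_k-t)^2)$. Trying $t=z_l$ for each $l$ shows that $\Lambda(z)\ge cN d_*(z)^2$.

### 2.3. Busemann functions and entropy

Let $\mathcal F$ be the manifold of complete flags, on which $g$ acts by $(g^T)^{-1}$. Let $\nu$ be its $O(N)$-invariant probability measure. In the frame $g$, a flag $\theta$ is read as $g^T\theta$. Let $P_j$ be the orthogonal projection on its $j$-dimensional subspace, and set
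$$p_j=P_j-\tfrac jN,\qquad K_Pu=Pu(1-P)+(1-P)uP .$$
If the $j$-vector $v_j$ represents $\theta_j$, the function $b_j=\log|g^Tv_j|$ has first and second derivatives $\langle p_j,u\rangle$ and $\langle K_{P_j}u,u\rangle$ along $ge^{tu}$. Hence $b=2\sum_j b_j$ has gradient and Hessian
$$s=\frac2\ell\sum_jp_j,\qquad K_\theta=\frac2{\ell^2}\sum_jK_{P_j}.$$

The eigenvalues of $s$ are $(N+1-2k)/\ell$. In an eigenbasis of $s$, the operator $K_\theta$ multiplies the entry $(k,l)$ by $2|k-l|/\ell^2$. Thus
$$|s|^2=\operatorname{tr}K_\theta=n,\qquad \operatorname{Ent}(X,g_0)=\sqrt n,\qquad |[u,s]|^2\le 2N\langle K_\theta u,u\rangle .$$

For a function $f$ on $\mathcal F$, let $L_uf$ be its derivative along $e^{tu}\theta$, and put $\nabla_u=\ell^{-1}L_u$. Since triangular matrices fix the flag,
$$\nabla_sf=0,\qquad \sum_i|\nabla_{e_i}f|^2=\ell^{-2}\sum_a|L_af|^2. \tag{4}$$
The Casimir operator of $\mathfrak{sl}_N$ vanishes on $C^\infty(\mathcal F)$. So for a tensor-valued $O(N)$-equivariant $f$,
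$$[\nabla_u,\nabla_v]f=-\ell^{-2}[u,v]\cdot f,\qquad \sum_i\nabla_{e_i}^2f=\ell^{-2}\sum_aa\cdot a\cdot f. \tag{5}$$

**Lemma 2.1.** *Let $x'=xe^z$.*

*i) For every flag, $|p_j(x')-p_j(x)|\le Cd_*(z)$ and $|(1-\mathsf J_z)p_j|\le Cd_*(z)$.*

*ii) There is $v\in\mathfrak p$, with $\|\operatorname{ad}v\|\le2$ and $2|v|^2\ge d_*(z)^2$, such that for every flag*
$$\langle s(x')-s(x),v\rangle\ge c\,\ell\,\langle K_\theta(x)v,v\rangle .$$
*If $2|v|^2<1$, then $v=z$.*

*Proof.* For $t\in\mathbb R$, write $z-t=v+z'$, where $v$ is obtained by clipping the eigenvalues to $[-1,1]$. Then $\operatorname{rank}z'\le|v|^2$.

For i), choose $t$ with $|v|=d_*(z)$. The matrix $e^v$ moves $P_j$ by at most $|v|$, and $e^{z'}$ moves it by at most $\sqrt{2\operatorname{rank}z'}$. The multiplier of $1-\mathsf J_z$ on the entry $(k,l)$ is at most $C(|v_k|+|v_l|)$, and the rows of $p_j$ have length at most 1.

For ii), let $t$ be a median of the $z_k$. For similarly ordered diagonal matrices $u,u'$,
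$$\langle K_Pu,u'\rangle=\sum P_{kl}^2(u_k-u_l)(u'_k-u'_l)\ge0.$$
So $\langle s,v\rangle$ increases from $xe^v$ to $x'$. Between $x$ and $xe^v$, the quantity $|[P,v]|^2$ has bounded logarithmic derivative, because $|\dot P|=|[P,v]|$ and $\|v\|\le1$. This gives the inequality. Since $0$ is a median of $v$, its traceless part has squared norm at least $|v|^2/2$, and we replace $v$ by that part. ∎

### 2.4. Barycenter

Let $\mathcal M$ be the set of probability measures on $\mathcal F$ that are absolutely continuous with respect to $\nu$. For $\mu\in\mathcal M$, the function $\int b\,d\mu$ has positive definite Hessian and positive asymptotic slope along every ray. Its unique minimum is the barycenter $x_0$.

We work in a frame at $x_0$. The symbol $E$ denotes the mean over $\theta\sim\mu$, and also over a uniform index $j$ when $p=p_j$ or $P=P_j$ occurs. In double means, a prime marks an independent copy. Thus $Es=0$. Put
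$$K=EK_\theta,\qquad H=E[s\otimes s],\qquad Q=\tfrac Nn\,E s^2 .$$
The $N\times N$ matrix $Q$ has trace $N$ and satisfies $0\le Q\le3$.

Let $p^{(2)}=p$ and $p^{(4)}=N^{-1/2}p\otimes p$. For $m=2,4$, let $\phi_m(\theta)$ be the mean over $j$ of $p^{(m)}\otimes p^{(m)}$, minus its $\nu$-mean. Put
$$\Sigma_m=E[p^{(m)}\otimes p^{(m)}],\qquad \Phi_m=E\phi_m=\Sigma_m-\Sigma_m(\nu),\qquad q=\langle p,p'\rangle/N .$$
Then $|q|\le1$, $|\Sigma_m|^2=N^2Eq^m$ and $\|\Sigma_4\|\le\|\Sigma_2\|$. By irreducibility of $\mathfrak p$, $|\Sigma_2(\nu)|\le1$. By concentration on $SO(N)$, $\langle p,p'\rangle$ has bounded moments under $\nu$, so $|\Sigma_4(\nu)|\le C/N$.

Define a linear operation $B\mapsto B^\sharp$ by $(p\otimes p)^\sharp u=pup$. It satisfies $|B^\sharp|\le|B|$. With $t=j/N$ we have
$$K_Pu=2t(1-t)u+(1-2t)(pu+up)-2pup,\qquad \sum_j(1-2t)p_j=\frac{\ell^2}{4N}\Big(s^2-\frac nN\Big).$$
Also $p^2=(1-2t)p+t(1-t)$. So $Q-1$ is a bounded multiple of a partial trace of $\Phi_2$, and $|Q-1|\le C\sqrt N|\Phi_2|$. Since $K=I$ for $\mu=\nu$, we get on $\mathfrak p$
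$$K=A+S,\qquad Au=\tfrac12u+\tfrac14(Qu+uQ),\qquad |S|\le C|\Phi_2|,\qquad \operatorname{tr}_{\mathfrak p}S=0. \tag{6}$$
Here $A$ acts on all symmetric matrices, and $\frac12\le A\le2$.

A *variation* of $\mu$ is a centered random vector $\xi(\theta)\in\mathfrak p$. In the direction $u$, it moves the measure by $\dot\mu=-\langle\xi,u\rangle\mu$. Derivatives along a variation are linear maps defined on $\mathfrak p$. The derivative $V$ of the barycenter satisfies
$$KV=E[s\otimes\xi].$$
We call $\xi$ *admissible* if $E[\xi\otimes\xi]\le I$, and *orthonormal* if equality holds. For admissible $\xi$ put
$$\mathcal D(\xi)=|\xi-s|_2^2+(n-|\xi|_2^2)+N|Q-1|^2,$$
$$\mathcal E=\min_{O\in O(\mathfrak p)}\mathcal D(O\xi)+|\Phi_2|^2+|\Phi_4|^2 .$$
Since $\sum_i|[u,e_i]|^2=N|u|^2$, the triangle inequality gives
$$2N\langle Ku,u\rangle\ge\big(\sqrt N|u|-\|\operatorname{ad}u\|\sqrt{2\mathcal D}\big)_+^2,\qquad |H|\le2(N+\mathcal D). \tag{7}$$
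This uses only the first two terms of $\mathcal D$, and it holds in a frame at any point.

### 2.5. Small eigenvalues of the Hessian

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $K$. For $0<\varepsilon\le\frac18$, let $\Pi$ be the spectral projection of $K$ on $[0,\varepsilon]$, and let $d$ be its rank. An admissible variation is *$\varepsilon$-tame* if $\|\Pi V\|\le1$. It then satisfies $|V|^2\le2n/\varepsilon^2$.

An orthonormal $\xi$ becomes $\varepsilon$-tame when it is replaced by $W\xi$, where $W=\max(1,V^*\Pi V)^{-1/2}$. Put
$$\mathcal X=\sum_{\lambda_i<\exp(-N^{1/4})}\log(1/\lambda_i).$$

**Lemma 2.2.** *i) We have $d\le C\varepsilon n+2N$ and*
$$-\log\det W\le Cd\log(en/d)+C\min(d,N)N^{1/4}+\mathcal X .$$

*ii) If $\varepsilon=\frac18$, then $d\le C|\Phi_2|^2$, and $N\sqrt d\le C\mathcal D(\xi)$ for every admissible $\xi$.*

*Proof.* i) The sum of the $i$ smallest eigenvalues is a concave function of a symmetric matrix. The spectrum of $K_\theta$ therefore gives $\lambda_i\ge ci/n$ for $i\ge2N$. The $i$-th singular value of $E[s\otimes\xi]$ is at most $\sqrt{n/i}$. Now apply the multiplicative inequalities for singular values to $\Pi V=\Pi K^{-1}E[s\otimes\xi]$.

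ii) The first bound follows from (6). If $d\ge1$, (7) gives $\mathcal D\ge cN$. For a unit vector $u$ in the range of $\Pi$,
$$\tfrac{2n}N\operatorname{tr}(Qu^2)-2\langle H^\sharp u,u\rangle=E|[u,s]|^2\le N/4 .$$
Summing over an orthonormal basis gives $\sum\operatorname{tr}(Qu^2)\le d/4+4\sqrt d\,(N+\mathcal D)/N$.

So either $N+\mathcal D\ge N\sqrt d/48$, or this sum is at most $d/3$. In the second case, at least $d/6$ pairs of eigenvalues of $Q$ have mean at most $2/5$. Then at least $c\sqrt d$ eigenvalues are at most $4/5$, and $N|Q-1|^2\ge cN\sqrt d$. ∎

**Lemma 2.3.** *For a $\frac18$-tame variation,*
$$|V-I|^2\le C(\mathcal D+|\Phi_2|^2),\qquad \operatorname{tr}V\le n-c\mathcal D+C|\Phi_2|^2 .$$

*Proof.* We have $|\Pi(V-I)|^2\le4d$ and $|E[s\otimes\xi]-I|^2\le2\mathcal D$. By (6), $|K-I|^2\le C(\mathcal D+|\Phi_2|^2)$. These give the first inequality.

Let $Q_k$ be the eigenvalues of $Q$. Convexity of $x^{-2}$, applied to the multipliers of $A$, gives
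$$|A^{-1}s|_2^2\le\frac nN\sum_k\frac{4Q_k}{(1+Q_k)^2}\le n-cN|Q-1|^2 .$$
Moreover $|A^{-1}s-s|_2^2\le CN|Q-1|^2$, since $\|s\|^2\le CN$. By polarization, $E\langle A^{-1}s,\xi\rangle\le n-c\mathcal D$.

Finally $V=E[A^{-1}s\otimes\xi]-A^{-1}SV$. Since $\operatorname{tr}S=0$, the trace of the last term is at most $C|S|(|A-I|+|V-I|)$ in absolute value. ∎

## 3. The main theorem

For $C'>1$ let
$$\mathcal U(C')=\{\mu\in\mathcal M:\ |\Phi_2|^2<C'N,\ |H|<C'N,\ K>1/C'\}.$$
Given $\lambda\ge2$, let $\dot\Phi_m^\flat$ denote the compression of $\dot\Phi_m$ to the spectral subspace $\{\Phi_m\le\lambda\}$.

**Theorem 3.1.** *There are positive constants $\delta,\lambda,c_0,C_0,C_1$ and, for large $N$, an equivariant $C^2$ map $F:\mathcal M\to X$, such that along every orthonormal variation:*

*i) if $\mu\notin\mathcal U(C_1)$, then $\log|\det dF|\le-2N$;*

*ii) if $|\Phi_2|\le\delta N$, then*
$$\log|\det dF|\le-c_0\mathcal E+\frac{C_0}N\sum_m|\dot\Phi_m^\flat|^2 .$$

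### 3.1. A correction of Matsushima type

Put $D_u=\nabla_u-\langle s,u\rangle$, $T_m=E[D\phi_m]$ and $U_m=E[\nabla\phi_m]$. We regard $T_m$ and $U_m$ as maps $\mathfrak p\to\mathfrak p^{\otimes m}$, or as elements of $\mathfrak p^{\otimes m}\otimes\mathfrak p$. On this space let $\mathsf M=\frac1N\sum_aa\otimes a$. Define
$$Z_m=-(\mathsf MT_m)^*\Phi_m,\qquad Z=\tau_2Z_2+\tau_4Z_4,\qquad F_1=\exp_{x_0}Z .$$

**Proposition 3.2.** *There are absolute constants $\tau_2,\tau_4$ with the following property. Let $\delta$ be small enough, and let $\lambda$ be large in terms of $\delta$. Suppose that $|\Phi_2|\le2\delta N$ and that $\xi$ is $\frac18$-tame. Then:*

*i) $|dF_1|_1\le n-c\mathcal E+\frac{C_\delta}N\sum_m|\dot\Phi_m^\flat|^2$, and $|\dot\Phi_m|^2\le Cn$;*

*ii) if $\mathcal E\le C_2N$ and $\lambda_1\le\frac18$, then $dF_1$ has at least $N/4$ singular values bounded by $C(C_2)\sqrt{\lambda_1}+o(1)$.*

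*Proof.* Put $w=\xi-s$ and $\mathcal E'=\mathcal D(\xi)+|\Phi_2|^2+|\Phi_4|^2$. Since $\xi$ may be replaced by $O\xi$, it suffices for i) to bound $\operatorname{tr}dF_1$ with $\mathcal E'$ in place of $\mathcal E$. We drop the index $m$ when possible.

We have $\|\Sigma_2\|\le3\delta N$. The second moment of $N^{1-m/2}p^{\otimes(m-1)}$ has operator norm at most $\|\Sigma_2\|$. Hence (1) gives
$$\|U\|^2\le C\|\Sigma_2\|/N,\qquad |E[\phi\otimes w]|^2\le N\|\Sigma_2\|\,|w|_2^2. \tag{8}$$
In particular $\dot\Phi=UV-E[\phi\otimes\xi]$ satisfies $|\dot\Phi|^2\le Cn$.

**First step: the curvature term.** Put $\zeta=-(\mathsf MD\phi)^*\Phi$, that is,
$$\langle\zeta,u\rangle=-\frac1N\sum_a\langle D_{[a,u]}\phi,\,a\Phi\rangle .$$
Then $Z_m=E\zeta$ and
$$\dot Z_m=(E\nabla\zeta)V-E[\zeta\otimes\xi]-(\mathsf MT)^*\dot\Phi. \tag{9}$$
We have $[D_u,D_v]=[\nabla_u,\nabla_v]$ and $\sum_i[e_i,[e_i,a]]=(N+2)a$. By antisymmetry of $\operatorname{ad}a$ and (5),
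$$\sum_iD_{e_i}D_{[a,e_i]}\phi=\frac{N+2}{2\ell^2}\,a\phi.$$
The tensor $\Phi$ has no $SO(N)$-invariant component, so $\sum_a|a\Phi|^2\asymp N|\Phi|^2$. Therefore
$$\operatorname{tr}E\nabla\zeta-E\langle\zeta,s\rangle=-\frac{N+2}{2N\ell^2}\sum_a|a\Phi|^2\le-c|\Phi|^2 .$$

Let $\Phi_p=N^{1-m/2}\Phi(p,\dots,p,\cdot)$. Then
$$E|\Phi_p|^2\le\|\Sigma_2\||\Phi|^2,\qquad \sum_a|(a\Phi)_p|^2\le C(N|\Phi_p|^2+|\Phi|^2).$$
Before averaging over $j$, the part of $\zeta$ containing $s$ is a bounded multiple of $N^{-1}[[\Phi_p,p],s]$. Cauchy–Schwarz over $a$ bounds the other part. This gives $|\zeta|\le CN^{-1/2}|\Phi_p|+CN^{-1}|\Phi|$.

Since $\zeta$ is linear and equivariant in $\Phi$, we have $L_a\zeta(\Phi)=[a,\zeta(\Phi)]-\zeta(a\Phi)$. With (4), we obtain
$$|\zeta|_2^2+|E\nabla\zeta|^2\le C\|\Sigma_2\||\Phi|^2/N. \tag{10}$$
By Lemma 2.3, the first two terms of (9) thus have trace at most $-c|\Phi|^2+C\sqrt\delta\,\mathcal E'$.

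**Second step: the sign of $\mathsf M$.** On $\mathbb R^N\otimes\mathbb R^N$, the operator $2\sum_aa\otimes a$ equals $\operatorname{tr}^*\operatorname{tr}$ minus the flip. So $\mathsf M=\mathsf M'-\mathsf M''$, where $\mathsf M'$ collects the contractions and $\mathsf M''$ the flips. We have $0\le\mathsf M'\le C$ and $\|\mathsf M''\|\le C/N$.

Put $\Delta=\dot\Phi-T=U(V-I)-E[\phi\otimes w]$. A contraction of $E[\phi\otimes w]$ equals $N^{1-m/2}E[p^{\otimes(m-1)}\otimes pw]$, whose squared norm is at most $\|\Sigma_2\||w|_2^2$. With (8),
$$-\langle\mathsf M'T,\dot\Phi\rangle\le\tfrac14\langle\mathsf M'\Delta,\Delta\rangle\le C\delta\mathcal E' .$$
Substituting $T=\dot\Phi-\Delta$ in the flip term, we get
$$\operatorname{tr}\dot Z_m\le-c|\Phi_m|^2+C\sqrt\delta\,\mathcal E'+\tfrac CN|\dot\Phi_m|^2+|I_m|, \tag{11}$$
where
$$I_m=\langle\mathsf M''\dot\Phi,E[\phi\otimes w]\rangle=\langle\mathsf M''(UV),E[\phi\otimes w]\rangle-2m\,E\big[q^{m-1}\operatorname{tr}(w\,p'p\,\xi')\big].$$

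**Third step: the terms $I_m$.** If $|\Phi_2|\le1$, then (8) gives $|I_m|\le\delta\mathcal E'+C|\dot\Phi_m|^2/(\delta N)$. Assume now that $|\Phi_2|\ge1$, so that $|\Sigma_2|\le2|\Phi_2|$.

Take $m=4$. Expanding the square gives $|U_4|^2\le CN^2Eq^2=C|\Sigma_2|^2$. Hence $|U_4V|^2\le C\mathcal E'$, and by (8) the first term of $I_4$ is at most $C\sqrt\delta\,\mathcal E'$.

The second term is at most $C\,E[q^2|w|(N+|w'|)]$. For fixed $p$, the mean of $q^2$ over $p'$ is at most $\|\Sigma_2\|/N\le3\delta$. Cauchy–Schwarz then gives
$$|I_4|\le C\sqrt\delta\,\mathcal E' .$$

Take $m=2$. Since $|E[\phi_2\otimes w]|^2\le N\|\Sigma_4\||w|_2^2$, the first term of $I_2$ is at most $C(\|\Sigma_2\|\|\Sigma_4\|)^{1/2}|w|_2$.

For the second term, define $G(v\otimes u)=G_vu=E[\langle v,p'\rangle\,p'u\,\xi']$. Let $v$ run over an orthonormal eigenbasis of $\Sigma_2$, with eigenvalues $\sigma_v$. By (1) and admissibility, $|G_v|^2\le N\sigma_v$. For any matrix $B$, Bessel's inequality gives
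$$\sum_v\sigma_v^{-1}|G_v^*B|^2\le E|p'B\xi'|^2\le N|B|^2 .$$
Ordering each pair $v,v'$ by the size of its eigenvalues, we get
$$|GG^*|^2\le2\sum_v\sum_{\sigma_{v'}\le\sigma_v}\operatorname{tr}(G_vG_v^*G_{v'}G_{v'}^*)\le2N^2|\Sigma_2|^2 .$$
Thus $E|G(p\otimes p)|^2=N\operatorname{tr}(G^*G\Sigma_4)\le2N^2|\Sigma_2||\Sigma_4|$, and
$$|I_2|\le C(|\Sigma_2||\Sigma_4|\mathcal D)^{1/2}.$$

Choose $\tau_2$ so that the gain $c\tau_2|\Phi_2|^2$ in (11) dominates the loss in Lemma 2.3. Then $\tau_2|I_2|$ is at most a small multiple of $\mathcal D$, plus $|\Phi_2|^2+C\tau_2^4(|\Phi_4|^2+N^{-2})$. Choose $\tau_4\gg\tau_2^4$. Both are now absolute constants. For small $\delta$, in both cases,
$$\operatorname{tr}(V+\dot Z)\le n-c\mathcal E'+\frac{C_\delta}N\sum_m|\dot\Phi_m|^2 .$$

Let $\Pi_m$ be the projection on $\{\Phi_m>\lambda\}$. If $\Pi_m\ne0$, then $\|\Sigma_2\|\ge\lambda$, and
$$N^{-1}|\dot\Phi_m-\dot\Phi_m^\flat|^2\le C\operatorname{tr}(\Pi_m\Sigma_m)+C\|\Sigma_2\|\le C\mathcal E'/\lambda .$$
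For large $\lambda$ we may therefore replace $\dot\Phi_m$ by $\dot\Phi_m^\flat$.

**Fourth step: the exponential map.** Substituting $\Phi=E\phi(\theta')$ in $\zeta$ writes $Z_m$ as the mean of
$$\Theta=\sqrt N\,q^{m-1}\Theta_1+N^{-3/2}q^{m-2}\Theta_2 .$$
Here $\Theta_1$ is a bounded combination of $N^{-1/2}[[p,p'],s]$ and $N^{-1}\sum_a[a,K_P[a,p']]$, and $\Theta_2$ is a bounded multiple of $[[p,p'],K_Pp']$.

Let $\nabla$ act on both flags. Then $\|\Theta_k\|\le C$, $|\nabla_u\Theta_k|\le CN^{-1/2}|u|$ and $|\nabla q|\le C/N$. Hence
$$\|\Theta\|\le C\sqrt N(|q|+N^{-1}),\qquad \nabla\Theta=B_1+B_2,\quad \|B_1\|\le C(|q|+N^{-1}),\quad |B_2|\le C. \tag{12}$$
It follows that $\|\operatorname{ad}(Z/\ell)\|\le1$ and $|\dot Z|\le C(1+\sqrt{\mathcal E'})$. The operator $\operatorname{ad}(Z/\ell)^2$ has trace at most $C|Z|^2$, and Hilbert–Schmidt norm at most $C\min(|Z|,|Z|^2)$. By (3),
$$|dF_1-V-\dot Z|_1\le C(|Z|^2+|Z|\sqrt{\mathcal E'}). \tag{13}$$
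By (10) this is at most $C\sqrt\delta\,\mathcal E'$, which proves i).

**Fifth step: proof of ii).** We may assume $\mathcal E'=\mathcal E$. In this step constants may depend on $C_2$.

Let $u$ be a unit eigenvector of $K$ for $\lambda_1$. By (7), $\|u\|\ge c$. In an eigenbasis of $u$, let $\mathcal O\subset\mathfrak p$ be spanned by the entries that join an eigenvalue of largest modulus to the $\lfloor N/2\rfloor$ eigenvalues of smallest modulus. The projection $\Pi_{\mathcal O}$ satisfies $|\Pi_{\mathcal O}B|\le C\min(\|B\|,|[u,B]|)$. Therefore
$$|\Pi_{\mathcal O}KV|_1\le\sqrt N\,|\Pi_{\mathcal O}s|_2\le CN\sqrt{\lambda_1}.$$

We have $\|KB\|\le C\|B\|$, $Eq^2=O(1/N)$ and $|V-I|=O(\sqrt N)$. So (12) gives $|\Pi_{\mathcal O}K\dot Z|_1=O(\sqrt N)$. By (10), the right side of (13) is $O(N^{3/4})$. Thus
$$|\Pi_{\mathcal O}K\,dF_1|_1\le CN\sqrt{\lambda_1}+o(N).$$
By Lemma 2.2, $K$ has only $O(1)$ eigenvalues below $\frac18$, and ii) follows. ∎

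### 3.2. Barycenters on the Grassmannians

The construction has parameters $\alpha,R,r_0,\mathsf t_0,\dots,\mathsf t_{r_0-1}$, chosen in this order. The first is small and the others are large. Define an even convex function by $\varphi(0)=0$ and
$$\varphi'(x)=R^{-2}x+(x-R)_+^8-(-x-R)_+^8 .$$

Fix $j$ with $t=j/N\in[\alpha,1-\alpha]$, and put $\kappa_t=2t(1-t)$. Normalize $b_j$ to vanish at $x_0$, and extend it to $GL(N)/O(N)=X\times\mathbb R$ independently of the second factor. For a probability measure $\mu'$, let $x(\mu')=x_0e^z$ minimize
$$\int b_j(x_0e^z,\theta)\,d\mu'+\operatorname{tr}\varphi(z) \tag{14}$$
over all symmetric $z$. This function is strongly geodesically convex. At its minimum, the mean $\bar P$ of $P_j$ equals $t-\varphi'(z)$. Hence $\|z\|\le R+1$ and $\operatorname{tr}\varphi'(z)=0$.

Draw $\theta\sim\mu$ and set $\mu_0=\mu$. Given $\mu_r$, let $x^r=x(\mu_r)$ and observe
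$$\sqrt{\mathsf t_r/N}\;p_j(x^r,\theta)+G_r ,$$
where $G_r$ is an independent standard Gaussian symmetric matrix. Let $\mu_{r+1}$ be the conditional law of $\theta$ given all observations so far.

Take $r$ uniform in $\{0,\dots,r_0-1\}$. We write $E_r$ for the mean under $\mu_r$, and $\mathbb E$ for the total mean.

For each such $j$, give the law of the projection of $x^r$ to $X$ the mass $2\kappa_t/\ell^2$. Put the remaining mass, which is $\asymp\alpha^2$, at $x_0$. This defines a probability measure $\mathsf w$ on $X$ that depends equivariantly on $\mu$. It is supported in the convex set $\mathcal B=\{x_0e^z:\|z\|\le2R+2\}$.

For a fixed point $x\in\mathcal B$, let $\mathcal R$ be the derivative of $\int\exp_x^{-1}(x')\,d\mathsf w(x')$ along the variation. Put $\mathcal G=\int\Lambda(z)\,d\mathsf w(xe^z)$.

**Proposition 3.3.** *Given small $\delta,\varepsilon>0$, the parameters can be chosen so that, whenever $|\Phi_2|\ge\delta N$ and $\xi$ is $\varepsilon$-tame,*
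$$|\mathcal R|_1-\mathcal G\le n-c\,\delta^{3/2}n .$$

*Proof.* Fix a tolerance $\eta>0$. The constants $C_\alpha$ and $C_R$ may also depend on the parameters chosen earlier.

**First step: the pieces have small covariance.** The covariance of $p=p_j(x^r)$ under $\mu_r$ is $\Sigma'+\Sigma''$. Here $\Sigma'$ is the covariance of the conditional mean of $p$ after the next observation, and $\Sigma''$ is the mean conditional covariance. Comparison with the linear estimator of $p$ gives $\|\Sigma''\|\le N/\mathsf t_r$.

The Hessian of (14) is at most $C_R$ on $\|z\|\le R+2$. One gradient step from $x^r$ therefore shows that the observation lowers the expected minimum by at least $\operatorname{tr}\Sigma'/C_R$. The minimum always lies in $[-(R+1)N,0]$. Thus
$$\mathbb E\operatorname{tr}\Sigma'\le C_RN/r_0,\qquad |\Sigma''|\le N/\sqrt{\mathsf t_r}. \tag{15}$$
The Gaussian likelihoods have bounded positive and negative moments. So, for fixed $r$, $\mathbb E\int(d\mu_r/d\mu)^2d\mu\le B_r$, where $B_r$ depends only on $\mathsf t_0,\dots,\mathsf t_{r-1}$.

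**Second step: the derivative of $x^r$.** We differentiate with the observations held fixed in parallel frames. Let $\hat\xi$ be $\xi$ minus the derivative of the log-likelihood. By (3),
$$\mathcal A\dot x^r=\ell\operatorname{Cov}_r(p,\hat\xi)+\mathcal C'V,$$
$$\mathcal A=\mathcal A_0-2(\Sigma'+\Sigma'')^\sharp\ge R^{-2},\qquad \mathcal A_0=K_{\bar P}+\mathcal C .$$
In an eigenbasis of $z$, the operators $\mathcal C$ and $\mathcal C'$ are $\mathsf H_z$ and $\mathsf J_z$ multiplied by the divided differences of $\varphi'$.

Put $L=E_r[p\otimes\xi]$. By (1), for fixed $r$, $\mathbb E|L|^2\le B_rN$ and $\mathbb E|E_r\xi|^2\le B_r$. Since $K_Pp=0$, observation number $k$ contributes a term of mean square at most $\mathsf t_k\mathbb E|\dot x^k|^2/(N\ell^2)$ to $\hat\xi-\xi$. By induction,
$$\mathbb E|\dot x^r|^2=O(n),\qquad \mathbb E|\hat\xi-\xi|^2=O(1).$$
So replacing $\operatorname{Cov}_r(p,\hat\xi)$ by $L$ costs $O(N)$ in mean trace norm. The logarithmic derivative of the law of the observations is $-E_r\hat\xi$. It also contributes only $O(N)$ to $|\mathcal R|_1$.

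The multipliers of $\mathcal A_0$ are at least $c_\alpha$. Indeed, the multiplier of $K_{\bar P}$ is at least $\alpha^2/4$, unless the two eigenvalues of $\bar P$ are both below $\alpha/2$ or both above $1-\alpha/2$. In that case the divided difference of $\varphi'$ is at least $c_\alpha$.

The multipliers of $\mathcal A_0^{-1}$ form a $C^4$ function of $(z_k,z_l)$ with norm at most $C_R$. Expanding it in a Fourier series gives $\|\mathcal A_0^{-1}p\|\le C_R$.

The multipliers of $\mathcal A_0-\kappa_t$ and of $\mathcal C'$ are at most $C(|\varphi'(z_k)|^{1/2}+|\varphi'(z_l)|^{1/2}+R^{-1})$. Put $\pi=N^{-1}\operatorname{tr}|\varphi'(z)|$. We obtain
$$|(\mathcal A_0^{-1}-\kappa_t^{-1})p|^2\le C_\alpha N(\pi+R^{-2}),\qquad |\mathcal A_0^{-1}\mathcal C'|^2\le C_\alpha n(\pi+R^{-2}),$$
$$|\Sigma'^\sharp\mathcal A_0^{-1}p|^2\le C_R\operatorname{tr}\Sigma',\qquad |\Sigma''^\sharp\mathcal A_0^{-1}L|_1\le C_\alpha|\Sigma''||L| .$$
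The third bound holds because $\Sigma'$ is the covariance of matrices of operator norm at most 1.

Now use $\mathcal A^{-1}-\mathcal A_0^{-1}=2\mathcal A^{-1}(\Sigma'+\Sigma'')^\sharp\mathcal A_0^{-1}$, together with (1), (15) and $|V|^2\le2n/\varepsilon^2$. Choose $r_0$ large, and then each $\mathsf t_r\gg B_r$. This gives
$$\mathbb E\big|\dot x^r-\ell\kappa_t^{-1}L\big|_1\le C_\alpha n\big(\sqrt{\mathbb E\pi}+R^{-1}\big)+\eta n. \tag{16}$$

**Third step: the penalty is paid for by $\mathcal G$.** Since $\operatorname{tr}\varphi'(z)=0$, the matrix $z$ has at least $\pi'N$ eigenvalues above $R$ and as many below $-R$, where $\pi'=(\pi/2-1/R)_+$.

Apply Weyl's inequalities for singular values to the triangle $x_0,x,x^r$. Seen from $x$, one of $x_0$ and $x^r$ has two groups of at least $\pi'N/2$ eigenvalues at distance at least $R$. Writing $\bar\pi$ for the mean of $\mathbb E\pi$ over $j$, we get
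$$\mathcal G\ge c_\alpha\,n\,(\bar\pi/2-1/R)_+^2\log R .$$
For large $R$ it follows that $\bar\pi\le\eta+\mathcal G/n$, and that the first term of (16) contributes at most $\mathcal G/2+\eta n$ to $|\mathcal R|_1$.

**Fourth step: the main term.** From now on all frames are transported from $x$, and $x^r=xe^z$. By (3) and (16), up to an error of trace norm at most $\mathcal G/2+C(\eta+\alpha^2/\varepsilon)n$,
$$\mathcal R=E[\psi\otimes\xi],\qquad \psi(\theta)=\frac2\ell\sum_j\mathbb E\big[\mathsf J_z\,p_j(x^r)\mid\theta\big].$$

The function $x/\sinh x$ is the Fourier transform of a probability measure, so $\mathsf J_z$ is an average of unitary conjugations. Two projections of ranks $j,j'$ have scalar product at most $\min(j,j')$, and this value is attained by nested projections. Also $\langle p_j,p_{j'}\rangle\ge0$ for nested projections. Hence $|\psi|^2\le|s|^2=n$.

Replace $\xi$ by $O\xi$ so that $|\mathcal R|_1=\operatorname{tr}\mathcal R$, and define $\gamma$ by $\gamma n=\mathcal G+|\psi-\xi|_2^2+n-|\xi|_2^2$. Then
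$$|\mathcal R|_1-\mathcal G\le n-\gamma n/2+C(\eta+\alpha^2/\varepsilon)n. \tag{17}$$

**Fifth step: a lower bound for $\gamma$.** We may assume $\gamma\le1$. Put $\gamma'=\gamma^{2/3}+\alpha^2$. Let $\tilde p_j=p_j(x^r)$ for the indices used in the construction, and $\tilde p_j=0$ for the others.

Lemma 2.1 i) bounds $|p_j(x)-\tilde p_j|^2$ and $|p_j(x)-\mathsf J_z\tilde p_j|^2$ by $C\Lambda(z)/N$. We use this when $\min(t,1-t)\ge\max(\alpha,\gamma^{1/3})$, and the trivial bound $CN\kappa_t$ otherwise. Both quantities then have mean at most $CN\gamma'$. Hence $|s(x)-\xi|_2^2\le Cn\gamma'$, and in particular $|Es(x)|^2\le Cn\gamma'$.

Apply Lemma 2.1 ii) from $x$ to $x_0$. Since $Es(x_0)=0$, it gives
$$c\,\ell\,\langle K(x)v,v\rangle\le|Es(x)|\,|v|.$$
By (7), either $|v|^2\le CN\gamma'$ or $\langle K(x)v,v\rangle\ge|v|^2/8$. In both cases $|v|^2\le CN\gamma'$. Therefore $|p_j(x_0)-\tilde p_j|^2$ has mean at most $CN\gamma'$.

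Using $|\bar P-t|^2\le N\pi$ and (15), we conclude that
$$\delta N\le|\Sigma_2|\le2\,|\mathbb E[\tilde p\otimes\tilde p]|+CN\gamma'\le CN(\gamma'+\eta).$$
If $\alpha$ and $\eta$ are small in terms of $\delta$ and $\varepsilon$, then $\gamma\ge c\delta^{3/2}$, and (17) gives the result. ∎

### 3.3. Proof of Theorem 3.1

Let $\beta\in[0,1]$ be a smooth function of $|\Phi_2|/(\delta N)$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define $F(\mu)$ as the center of mass of $(1-\beta)\,\mathrm{Dirac}_{F_1}+\beta\mathsf w$. It lies in $\mathcal B$.

**Lemma 3.4.** *Suppose $\lambda_i<\exp(-N^{1/4})$. Along a tame variation, $dF$ has at least $iN/4$ singular values bounded by $N^{O(1)}\sqrt{\lambda_i}$.*

*Proof.* Call a quantity *small* if it is at most $N^{O(1)}\sqrt{\lambda_i}$.

On the span of the first $i$ eigenvectors of $K$, some $K_\theta$ has trace at most $i\lambda_i$. This span is therefore at small distance from an $i$-dimensional space of traceless matrices that are diagonal in a common basis. A vertex of the section of the unit cube by that space has, up to sign, at least $i/2$ entries equal to 1. Being traceless, it also has at least $i/2$ entries that are $\le0$.

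So the span contains a matrix $u$ with a spectral gap of size at least $1/(2N)$, and with at least $i/2$ eigenvalues on each side. Let $\varsigma\in O(N)$ be the corresponding reflection. Its $(-1)$-eigenspace $\mathfrak p_-\subset\mathfrak p$ has dimension at least $iN/4$. Since $|[u,s]|_2$ is small, so is the $L^2(\mu)$ distance from $\theta$ to $\varsigma\theta$.

Write $F=\exp_{x_0}\mathcal Z(\mu)$. The formulas defining $\mathcal Z$ make sense for every probability measure read in a frame, and they are $O(N)$-equivariant. They consist of boundedly many operations of three kinds:

- integration of functions whose derivatives are polynomially bounded in $N$;
- Bayes' formula, with likelihoods whose powers, inverse powers and derivatives have polynomially bounded Gaussian moments;
- minimization, in a region where $\|z\|=O(1)$, of functions whose Hessian is at least $R^{-2}$.

Hence the first variation $\Psi(\mu,\theta)$ of $\mathcal Z$, its second variation, and their first two derivatives in the flags are all $N^{O(1)}$.

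By equivariance, the following hold up to small errors. The matrices $\mathcal Z$, $s$ and $\Psi$ are fixed by $\varsigma$, the last two in $L^2(\mu)$. The operators $K$ and $E\nabla\Psi$ commute with $\varsigma$.

Moreover $K\ge c/N$ on $\mathfrak p_-$, since $\ker K_\theta$ is nearly fixed by $\varsigma$ for most $\theta$. So $V=K^{-1}E[s\otimes\xi]$ has small component in $\mathfrak p_-$. The same then holds for $\dot{\mathcal Z}=(E\nabla\Psi)V-E[\Psi\otimes\xi]$ and, by (3), for $dF$. ∎

We now prove the theorem. Replace the orthonormal variation by $W\xi$. We use the threshold $\frac18$ if $|\Phi_2|\le2\delta N$, and a smaller threshold $\varepsilon$ otherwise. Differentiating the equation of the center of mass gives
$$\mathcal H\,dF=(1-\beta)\,\mathsf J\,dF_1+\beta\mathcal R+B_0 .$$
Here $\mathsf J$ is a contraction. The term $B_0$ comes from $\dot\beta$; it has rank one, has norm $O(N)$, and vanishes when $\beta=0$. The operator $\mathcal H$ is the mean of the $\mathsf H_z$. So $\|\mathcal H\|=O(1)$, and $\log\det\mathcal H\ge\beta\mathcal G$ by concavity.

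Apply (2) to $\mathcal H\,dF$. If $\mathcal X>0$, choose, among the indices that occur in $\mathcal X$, the $i$ that maximizes $i\log(1/\lambda_i)$. Then $\mathcal X\le C(\log N)\,i\log(1/\lambda_i)$. The singular values from Lemma 3.4 therefore contribute at most $-\mathcal X-N^{5/4}/20$. For the original orthonormal variation we get
$$\log|\det dF|\le(-\log\det W-\mathcal X)+(1-\beta)(|dF_1|_1-n)-c\beta\delta^{3/2}n+|B_0|_1, \tag{18}$$
with the extra term $-N^{5/4}/20$ when $\mathcal X>0$. The right side is computed along $W\xi$.

If $|\Phi_2|\le2\delta N$, Lemma 2.2 bounds the first term of (18) both by $C\delta\log(1/\delta)\,\mathcal E$ and by $C\delta^2\log(1/\delta)\,n$. Fix $\delta$ so small that these are at most half of the gains in Propositions 3.2 and 3.3 respectively.

If $|\Phi_2|>2\delta N$, that term is at most $C\varepsilon\log(1/\varepsilon)\,n$. Fix $\varepsilon$ so that this is at most half of the gain in Proposition 3.3. It follows that $\log|\det dF|\le-c_\delta n$ whenever $|\Phi_2|\ge\delta N$.

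Suppose $|\Phi_2|\le\delta N$, so that $\beta=0$. Then ii) follows from (18) and Proposition 3.2 i), because $|W\xi-\xi|_2^2\le n-|W\xi|_2^2$ and $\|W\|\le1$.

Along $W\xi$, the error term in Proposition 3.2 i) is at most $C_3N$, for a constant $C_3$. So i) holds if $\mathcal X>0$, or if $\mathcal E\ge C_2N$ for a suitable $C_2$. In the remaining case, (7) shows that for large $C_1$ the measure can lie outside $\mathcal U(C_1)$ only through $\lambda_1\le1/C_1$. We then insert the singular values of Proposition 3.2 ii) in (2). For large $C_1$ they contribute less than $-(C_3+2)N$. ∎

## 4. The volume of representations

In this section constants may depend on all the parameters, but not on $N$. We put $|\Phi|^2=|\Phi_2|^2+|\Phi_4|^2$.

### 4.1. Changing the density

Let $f(x)=\lambda\sqrt{\lambda^2+x^2}$. For a constant $\tau$ to be chosen, consider the invariant function on $\mathcal M$
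$$\mathcal P(\mu)=\frac\tau N\sum_m\operatorname{tr}f(\Phi_m).$$
Taking the motion of the barycenter into account, its first variation is the function
$$\chi=\chi_0-\langle K^{-1}E\nabla\chi_0,\,s\rangle,\qquad \chi_0=\frac\tau N\sum_m\langle f'(\Phi_m),\phi_m\rangle .$$
Let $h$ be its second derivative along affine lines $\dot\mu=-\xi\mu$, viewed as a quadratic form on centered functions $\xi\in L^2(\mu)$.

Since $E\nabla\chi=0$, the acceleration of the barycenter drops out, and $h=h^++h^-$. The form $h^+$ is the Hessian of $\frac\tau N\sum\operatorname{tr}f$ evaluated on the $\dot\Phi_m$. With $v=K^{-1}E[\xi s]$,
$$h^+(\xi)\ge\frac{c\tau}N\sum_m|\dot\Phi_m^\flat|^2,\qquad h^-(\xi)=E\nabla_v\nabla_v\chi-2E[\xi\,\nabla_v\chi].$$
Here $c$ is absolute.

**Lemma 4.1.** *Suppose $\|H\|\le C'N$ and $K\ge1/C'$. Then $\sup|\chi|\le C\min(1,|\Phi|)$ and $\|h^-\|\le CN^{-1/2}$. On the span of an orthonormal variation,*
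$$|h^-|_1\le C\sqrt N,\qquad |\operatorname{tr}h^-|+|h^-|^2\le o(1)\,\mathcal E .$$

*Proof.* We have $\|f'(\Phi_m)\|\le\lambda$ and $|p^{(m)}|\le\sqrt N$. For a unit vector $u$, $|\nabla_up^{(m)}|\le CN^{-1/2}$ and $|\nabla_u^2p^{(m)}|\le C/N$. Hence
$$|\chi|\le C,\qquad |\nabla\chi|\le C/N,\qquad \|\nabla^2\chi\|\le CN^{-3/2}.$$
Since $\|V\|^2\le CN$ and $|V|^2\le Cn$, the bounds on $\|h^-\|$ and $|h^-|_1$ follow. They imply the last assertion when $\mathcal E\ge N^{3/4}$.

Now use $|f'(\Phi_m)|\le|\Phi_m|$ instead, and apply (4) as in the proof of (10). This gives $|\chi|\le C|\Phi|$ and $|\nabla\chi|+|\nabla^2\chi|\le C|\Phi|/N$. By (4) and (5), $\nabla_s\chi=0$ and $|\operatorname{tr}E\nabla^2\chi|\le C|\Phi|^2/N$.

After replacing $\xi$ by $O\xi$, we have $|V-I|+|\xi-s|_2\le C\sqrt{\mathcal E}$. If $\mathcal E\le N^{3/4}$, it follows that $|\operatorname{tr}h^-|\le CN^{-5/8}\mathcal E$ and $|h^-|\le CN^{-1/4}|\Phi|$. ∎

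For $t\in[0,1]$, let $\mathcal T_t\mu$ be the probability measure proportional to $e^{t\chi}\mu$.

**Lemma 4.2.** *Let $\mu_1,\mu_2\in\mathcal U(3C_1)$. Suppose $\mathcal T_t\mu_2=e^{\epsilon}\,\mathcal T_t\mu_1$, where $\sup|\epsilon|\le N^{-1/2}$. Then $\log(d\mu_2/d\mu_1)$ is bounded by $C$, and its $L^2(\mu_1)$ norm is at most $C\sup|\epsilon|$. In particular $\mathcal T_t$ is injective on $\mathcal U(3C_1)$.*

*Proof.* Boundedness follows from Lemma 4.1. The squared $L^2$ norm is therefore comparable to
$$\Delta^2=\int\log\frac{d\mu_2}{d\mu_1}\,d(\mu_2-\mu_1)=\int\big(t(\chi_1-\chi_2)+\epsilon\big)\,d(\mu_2-\mu_1). \tag{19}$$
Let $x_1$ and $x_2=x_1e^z$ be the barycenters. At $x_1$ we have $|\int s\,d\mu_2|\le C\sqrt N\Delta$ and $\int K_\theta\,d\mu_2\ge c$. Lemma 2.1 gives $d_*(z)\le C\Delta$. So each $p_j$ changes by at most $C\Delta$ between the two frames.

Consider the contribution of the terms $\chi_0$ to (19). Up to $CN^{-1/2}\Delta$, it equals
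$$\frac{t\tau}N\sum_m\big\langle f'(\Phi_m(\mu_1))-f'(\Phi_m(\mu_2)),\ \Phi_m(\mu_2)-\Phi_m(\mu_1)\big\rangle ,$$
which is $\le0$ by convexity. The terms of $\chi$ that are linear in $s$ contribute at most $CN^{-1/2}\Delta$. Hence $\Delta\le CN^{-1/2}$.

By Lemma 2.1 ii), the barycenter of any measure on the segment $[\mu_1,\mu_2]$ is now $x_1e^z$ with $|z|\le CN^{-1/2}$. So Lemma 4.1 applies along the whole segment, and there $h\ge-CN^{-1/2}$. Then (19) gives $\Delta^2\le CN^{-1/2}\Delta^2+C\Delta\sup|\epsilon|$. ∎

### 4.2. Proof of the inequality

Both sides of the inequality are multiplicative under finite covers. We may therefore assume that $\rho$ takes values in the identity component of the isometry group.

Scale $g$ so that $\operatorname{Ent}(Y,g)<\sqrt n$. By smoothing a multiple of the distance to a point $o$, choose a smooth function $r$ on $\widetilde Y$ with $|dr|\le\sqrt n$, with bounded higher derivatives, and with $\sum_\gamma e^{-r(\gamma o)}<\infty$. Let $\mu_y\in\mathcal M$ be the normalization of
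$$\sum_{\gamma\in\pi_1(Y)}e^{-r(\gamma^{-1}y)}\rho(\gamma)_*\nu .$$
This family is equivariant. Before normalization, the logarithm of its density has $y$-gradient of length at most $\sqrt n$ at almost every flag. Put $\mathcal E_0(\mu)=|\Phi|^2+|H-I|^2$, and note that $\mathcal E\ge c\min(1,\mathcal E_0)$.

**Proposition 4.3.** *There is $c_N>0$, depending only on $N$, such that*
$$|\operatorname{vol}(\rho)|\le\int_Y\big(1-c_N\min(1,\mathcal E_0(\mu_y))\big)\,dv_g .$$

Letting $\operatorname{Ent}(Y,g)$ tend to $\sqrt n$ by scaling, this gives Theorem 1.2 i).

*Proof.* **First step: the corrected measures.** By Lemma 4.2, the equation $\mathcal T_t\mu=\mu_y$ has at most one solution $\mu_{y,t}$ in $\mathcal U(3C_1)$.

On bounded log-densities modulo constants, the differential of $\mathcal T_t$ is the identity plus an operator of finite rank. It is injective because $1+th\ge\frac12$. So the set of $(y,t)$ for which the solution exists is open, and the solution is smooth on it.

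Choose an invariant cutoff $\varpi:\mathcal M\to[0,1]$, built from $|\Phi_2|$, $|H|$ and the spectrum of $K$. We take it equal to 1 on $\mathcal U(C_1)$ and to 0 outside $\mathcal U(2C_1)$, with derivative at most $N^C$ along unit vectors of $L^2(\mu)$. Solutions have densities bounded above and below with respect to $\mu_y$. So a limit of solutions in $\mathcal U(2C_1)$ is a solution in $\mathcal U(3C_1)$. Hence
$$\Omega=\varpi(\mu_{y,t})\,F(\mu_{y,t})^*\omega$$
extends by zero to a $C^1$ form on $Y\times[0,1]$. By Stokes' formula,
$$\operatorname{vol}(\rho)=\int_{Y\times\{1\}}\Omega+\int_Y(1-\varpi(\mu_y))\,F(\mu_y)^*\omega\ \pm\int_{Y\times[0,1]}d\Omega. \tag{20}$$

**Second step: their variation.** Let $\xi$ be the variation of $\mu_{y,t}$ in $y$. Differentiating the equation shows that $\xi-t\dot\chi$ differs by a constant from a vector of length at most $\sqrt n$ at almost every flag. Its variance under $\mu_{y,t}$ is therefore at most $n$.

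In a suitable orthonormal basis of $T_yY$, the components of $\xi$ are $\sigma_i\xi_i$, with $(\xi_i)$ orthonormal. Put $h_i^\pm=h^\pm(\xi_i)$. Then
$$\sum_i\sigma_i^2(1+2th_i^++2th_i^-)\le n .$$
By the arithmetic-geometric mean inequality, and since $|h_i^-|\le\frac14$,
$$\sum_i\log\sigma_i\le-\frac12\sum_i\log(1+th_i^+)+|\operatorname{tr}h^-|+2|h^-|^2. \tag{21}$$

Let $A_i=N^{-1}\sum_m|\dot\Phi_m^\flat(\xi_i)|^2$. We have $|U_mv|^2\le CN$ and $|E[\phi_m\xi_i]^\flat|^2\le(\lambda+1)N$. So $A_i$ is bounded independently of $N$ and $\tau$. Fix $\tau$ so large that $\frac12\log(1+c\tau A)\ge C_0A$ on that bounded range of $A$.

Then (21), Lemma 4.1 and Theorem 3.1 ii) show that the first integrand in (20) is at most $e^{-c_0\mathcal E/2}$ in absolute value.

The other two integrands vanish unless the relevant measure lies outside $\mathcal U(C_1)$. By (21), $\prod\sigma_i\le e^{C\sqrt N}$. The variation in $t$ has $L^2$ norm at most $C$. By Theorem 3.1 i), these two terms together have density at most $e^{-N}$ on $Y$.

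**Third step: the sum of the three terms.** Suppose that $\mu_{y,1}$ exists and that $\mathcal E_0(\mu_{y,1})\le e^{-\sqrt N}$. Its function $\chi$ is then bounded by $C\mathcal E_0(\mu_{y,1})^{1/2}$. By Lemmas 4.2 and 2.1, the measure $\mu_y$ and every solution $\mu_{y,t}$ satisfy $\mathcal E_0\le N^C\mathcal E_0(\mu_{y,1})$. They lie in $\mathcal U(C_1)$, so the last two terms of (20) vanish above $y$. The density at $y$ is thus at most $1-N^{-C}\mathcal E_0(\mu_y)$.

At any other $y$, the total density is at most $1-ce^{-\sqrt N}+e^{-N}$. ∎

### 4.3. Proof of the equality case

An equivariant homothety clearly gives equality. Conversely, assume equality and normalize $\operatorname{Ent}(Y,g)=\sqrt n$. We first keep $\rho$ in the identity component. Apply Proposition 4.3 to the metrics $(1+1/k)g$, and call the resulting measures $\mu_y^k$.

**First step: uniform convergence.** The functions $\min(1,\mathcal E_0(\mu_y^k))$ tend to 0 in $L^1(Y)$. Where $\mathcal E_0$ is below a small threshold depending on $N$, (6) gives $K\ge\frac12$. There these functions are Lipschitz, uniformly in $k$. So they tend to 0 uniformly, and $H,K\to I$ uniformly.

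**Second step: a limit map.** Let $f_k(y)$ be the barycenter of $\mu_y^k$. By (1), $|df_k|^2\le n+o(1)$ uniformly as $k\to\infty$. Compose $f_k$ with an isometry so that it sends $o$ to a fixed point. A subsequence converges to a Lipschitz map $f_\infty$, which is equivariant for a limit $\rho_\infty$ of conjugates of $\rho$.

We have $|df_\infty|^2\le n$. By weak continuity of Jacobians, $|\int_Y\operatorname{Jac}f_\infty|=\operatorname{vol}(Y,g)$. So, for one of the two orientations, $df_\infty$ is almost everywhere an orientation-preserving isometry.

**Third step: the limit is an isometry.** A Lipschitz map with this property is a smooth local isometry [KMS, Theorem 1.1]. Since $\widetilde Y$ is complete and $X$ is simply connected, $f_\infty$ is an isometry. Thus $\rho_\infty$ is an isomorphism onto a cocompact lattice.

By Weil's theorem [W], every representation close enough to $\rho_\infty$ is conjugate to it. Hence $\rho$ is conjugate to $\rho_\infty$, and there is a $\rho$-equivariant isometry $f$.

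If we passed to a normal subgroup of finite index, then for every $\gamma\in\pi_1(Y)$ the isometry $\rho(\gamma)^{-1}f\gamma f^{-1}$ centralizes a cocompact lattice. It is therefore trivial, and $f$ is equivariant for the whole group. This proves Theorem 1.2. ∎

## 5. Applications

Let $N\ge N_0$, and let $(M,g_0)$ be a closed oriented manifold locally isometric to $SL(N,\mathbb R)/SO(N)$.

**Corollary 5.1.** *For every continuous map $f:Y\to M$ of nonzero degree,*
$$\operatorname{Ent}(Y,g)^n\operatorname{vol}(Y,g)\ge|\deg f|\operatorname{Ent}(M,g_0)^n\operatorname{vol}(M,g_0).$$
*Equality holds if and only if $f$ is homotopic to a locally homothetic covering. The same statement holds for the topological entropy of the geodesic flows.*

*Proof.* Apply Theorem 1.2 to $\rho=f_*$, whose volume is $\deg f\cdot\operatorname{vol}(M,g_0)$. By [Man], the topological entropy is at least the volume entropy, with equality in nonpositive curvature. ∎

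**Corollary 5.2.** *Every representation $\rho$ of $\pi_1(M)$ in $\mathrm{Isom}^+(X)$ satisfies $|\operatorname{vol}(\rho)|\le\operatorname{vol}(M,g_0)$. If $(Y,g)$ has Ricci curvature at least $-(n-1)g$, then every representation $\rho$ of $\pi_1(Y)$ satisfies*
$$\operatorname{vol}(Y,g)\ge\Big(\frac{\operatorname{Ent}(X,g_0)}{n-1}\Big)^n|\operatorname{vol}(\rho)| .$$

*Proof.* For the first assertion take $Y=M$. It is also a consequence of Margulis superrigidity, which we have not used. For the second, Bishop's inequality gives $\operatorname{Ent}(Y,g)\le n-1$. ∎

## References

[AFKS] N. Alon, E. Fischer, M. Krivelevich, M. Szegedy, *Efficient testing of large graphs*, Combinatorica 20 (2000).

[AMR] C. Auderset, C. Mazza, E. Ruh, *Grassmannian estimation*, arXiv:0809.3697.

[BCG1] G. Besson, G. Courtois, S. Gallot, *Volume et entropie minimale des espaces localement symétriques*, Invent. Math. 103 (1991).

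[BCG2] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BCG3] G. Besson, G. Courtois, S. Gallot, *Minimal entropy and Mostow's rigidity theorems*, Ergodic Theory Dynam. Systems 16 (1996).

[BCG4] G. Besson, G. Courtois, S. Gallot, *Inégalités de Milnor–Wood géométriques*, Comment. Math. Helv. 82 (2007).

[BI] D. Burago, S. Ivanov, *Boundary rigidity and filling volume minimality of metrics close to a flat one*, Ann. of Math. 171 (2010).

[CF1] C. Connell, B. Farb, *Minimal entropy rigidity for lattices in products of rank one symmetric spaces*, arXiv:math/0101045.

[CF2] C. Connell, B. Farb, *The degree theorem in higher rank*, J. Differential Geom. 65 (2003), and its erratum.

[CF3] C. Connell, B. Farb, *Some recent applications of the barycenter method in geometry*, arXiv:math/0204093.

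[EM] A. El Alaoui, A. Montanari, *An information-theoretic view of stochastic localization*, arXiv:2109.00709.

[J] H. C. Jang, *Entropy stability for products of negatively curved symmetric spaces*, arXiv:2410.10982.

[Ka] H. Karcher, *Riemannian center of mass and mollifier smoothing*, Comm. Pure Appl. Math. 30 (1977).

[KMS] R. Kupferman, C. Maor, A. Shachar, *Reshetnyak rigidity for Riemannian manifolds*, arXiv:1701.08892.

[Man] A. Manning, *Topological entropy for geodesic flows*, Ann. of Math. 110 (1979).

[Mat] Y. Matsushima, *On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces*, Ann. of Math. 75 (1962).

[Me] L. Merlin, *Minimal entropy for uniform lattices in product of hyperbolic planes*, Comment. Math. Helv. 91 (2016).

[Ru] Y. Ruan, *The Cayley hyperbolic space and volume entropy rigidity*, arXiv:2203.14418.

[W] A. Weil, *On discrete subgroups of Lie groups II*, Ann. of Math. 75 (1962).
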